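\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{thmAlfa}{Theorem}
\renewcommand{\thethmAlfa}{\Alph{thmAlfa}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Asymptotic smoothness and coarse embeddings]{Asymptotic smoothness, cotype and coarse embeddings into $\ell_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 46B80, 46B85. Secondary: 46B06, 46B20}
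\keywords{Asymptotic smoothness, cotype, coarse embeddings, uniform embeddings}

\begin{abstract}
For $2<q<\infty$, we show that $L_q$ embeds neither coarsely nor uniformly into any of the spaces $\ell_p$, $1\le p<\infty$. In particular, $L_p$ does not coarsely embed into $\ell_p$ when $p>2$. This follows from a general obstruction: if $\ell_q(\ell_s)$ embeds coarsely or uniformly into a uniformly curved space with cotype $r$ and with the asymptotic smoothness property $\mathsf N_p$, then $q/s\le r/p$. This inequality is optimal. We then determine which spaces $\ell_q(\ell_s)$, which subspaces of $L_q$ and, for $p>2$, which spaces $\ell_p(X)$ embed coarsely or uniformly into $\ell_p$.
\end{abstract}

\maketitle

\section{Introduction}

Many obstructions to non-linear embeddings between Banach spaces come from asymptotic smoothness. Causey and Lancien \cite{CL} studied two quantitative forms of it, the properties $\mathsf A_p$ and $\mathsf N_p$, from the point of view of linear embeddings. Much of the interest of these properties is non-linear. They are stable under coarse Lipschitz equivalences \cite{CFL}, and estimates of this kind restrict coarse Lipschitz embeddings into reflexive spaces \cite{KR}. For $p=\infty$ they even restrict coarse embeddings \cite{BLS,BLMS}. For finite $p$, the exponent alone cannot do so, because $\ell_s$ embeds coarsely and uniformly into $\ell_p$ for every $p\ge s$. We refer to \cite{BL} for an account of the subject.

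This difficulty is already visible among the Lebesgue spaces. Mendel and Naor \cite{MN08} proved that $L_q$ embeds coarsely, or uniformly, into $L_p$ exactly when $q\le \max\{p,2\}$. The answer is the same for $\ell_q$ and $\ell_p$ (see \cite{Nowak,AB}). The case left over is that of embeddings of $L_q$ into $\ell_p$ for $2<q\le p$. Its best known instance asks whether $L_p$ coarsely embeds into $\ell_p$ for $p>2$ (see \cite{Baudier}), and to our knowledge it has remained open. Local invariants cannot decide it, since every locally finite subset of $L_p$ bi-Lipschitz embeds into $\ell_p$ (see \cite{Ostrovskii}). Bounded sets cannot decide it, since the unit balls are uniformly homeomorphic. The theorem of Kalton and Randrianarivony \cite{KR} excludes coarse Lipschitz embeddings, but it does so through the subspace $\ell_2$, which does coarsely embed into $\ell_p$. We settle all the remaining cases.

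\begin{thmAlfa}\label{A}
Let $1\le p,q<\infty$. Then $L_q$ embeds coarsely into $\ell_p$ if and only if it embeds uniformly into $\ell_p$, if and only if $q\le 2$.
\end{thmAlfa}

In Section \ref{properties} we recall the properties $\mathsf A_p$ and $\mathsf N_p$, and Pisier's class of uniformly curved spaces. This class contains all subspaces of quotients of super-reflexive Banach lattices, and the reflexive Schatten classes. Section \ref{tools} collects four short lemmas. In Section \ref{reduction} we restrict a map defined on $\ell_q(\ell_s)$ to a finite configuration, on which it splits along a finite dimensional decomposition. In Section \ref{ratio} we prove our main result. It says that the quantity detected by coarse embeddings is the \emph{ratio} of the cotype to the exponent of asymptotic smoothness.

\begin{thmAlfa}\label{B}
Let $1\le s,q<\infty$, $1<p<\infty$ and $2\le r<\infty$. Let $Y$ be a uniformly curved Banach space with cotype $r$ and property $\mathsf N_p$. If $\ell_q(\ell_s)$ embeds coarsely or uniformly into $Y$, then
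\[\frac qs\le \frac rp.\]
\end{thmAlfa}

Here is the idea. A point of our configuration is a matrix whose columns are revealed in $M$ successive stages. Each row is non-zero at exactly $L$ stages, which form its \emph{pattern}. Weak compactness splits the embedding into blocks, one for each stage. After a smoothing, we follow the effect on these blocks of a complete change of one row. There is no effect before the first stage of that row. There is almost none after its last stage, provided that the rows which end early vastly outnumber those which end later. Moreover, the effects of different rows add up almost linearly. Cotype then shows that moving one stage of the pattern alters the effect by $O(L^{-q/(sr)})$. By Ramsey's theorem, the effect is essentially a sum of $L$ successive blocks of that size. Asymptotic smoothness bounds it by $O(L^{1/p-q/(sr)})$, while it has to stay bounded below.

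In Section \ref{additive} we apply the same smoothing to maps with values in $L_p$. In Section \ref{final} we prove Theorem \ref{A}, we show that Theorem \ref{B} is optimal, and we obtain the following classification.

\begin{thmAlfa}\label{C}
Let $1\le p<\infty$. The following statements hold both for coarse and for uniform embeddings.
\begin{enumerate}[(i)]
\item For $1\le q,s<\infty$, the space $\ell_q(\ell_s)$ embeds into $\ell_p$ if and only if $q\le s\le 2$ or $q=s\le p$.
\item For $2<q\le p$, a subspace of $L_q$ embeds into $\ell_p$ if and only if it is linearly isomorphic to a subspace of $\ell_q\oplus\ell_2$.
\item For $p>2$ and any Banach space $X$, the space $\ell_p(X)$ embeds into $\ell_p$ if and only if $X$ is linearly isomorphic to a subspace of $\ell_p$.
\end{enumerate}
\end{thmAlfa}

Several ingredients have earlier sources. Taking weak limits along Hamming type graphs goes back to \cite{KR}. Smoothing a map before applying cotype is the method of \cite{MN08}. Transferring spectral estimates to vector valued functions is familiar from the work on super-expanders \cite{Lafforgue,Pisier10,MN14}. When $Y$ is a Hilbert space, Theorem \ref{B} follows from the linear theory of subspaces of $L_0$ \cite{AMM,Kalton,Ran}. Finally, work of A.~Eskenazis and A.~Naor on coarse and uniform embeddings into $L_p$ has been announced. We have not seen it, and we claim no priority for the purely local statements of Section \ref{additive}. These are not used in the proofs of Theorems \ref{A} and \ref{B}.

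\section{The embeddings and the properties}\label{properties}

Banach spaces are real, and $L_p=L_p[0,1]$. We write $[M]=\{1,\ldots,M\}$, and $[M]^L$ for the set of subsets of $[M]$ with $L$ elements. Intervals of indices are intervals of integers. We view $\ell_q(\ell_s)$ as a space of matrices, with unit vectors $e_{v,k}$ and norm $(\sum_v(\sum_k|x_{v,k}|^s)^{q/s})^{1/q}$. The index $v$ labels the rows.

For a map $g:X\to Y$ between Banach spaces and $t>0$, let $\omega_g(t)$ be the supremum of $\|g(x)-g(y)\|$ over $\|x-y\|\le t$, and let $\rho_g(t)$ be its infimum over $\|x-y\|\ge t$. The map $g$ is a \emph{coarse embedding} if $\omega_g$ is finite and $\rho_g(t)\to\infty$ as $t\to\infty$. It is a \emph{uniform embedding} if $\rho_g$ is positive and $\omega_g(t)\to0$ as $t\to 0$. We only use the following common consequence of the two notions.

\begin{lemma}\label{normal}
If $X$ embeds coarsely or uniformly into $Y$, then there are $f:X\to Y$ and $R>0$ such that, for all $x,y\in X$,
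\begin{equation}\label{f}
\begin{gathered}
\|f(x)-f(y)\|\le 1+\|x-y\|,\\
\|f(x)-f(y)\|\ge 10\quad\text{whenever}\quad \|x-y\|\ge R.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Let $g$ be the embedding. In both cases there are $t,t',c>0$ with $\omega_g(t)\le c$ and $\rho_g(t')\ge 10c$. Take $f(x)=g(tx)/c$ and $R=t'/t$. For the upper estimate, cut the segment $[x,y]$ into pieces of length at most $1$.
\end{proof}

The next theorem gathers the known facts on Lebesgue spaces. See \cite{MN04,MN08} for $(i)$, \cite{AMM,Nowak,AB} for $(ii)$, and Chapter 8 of \cite{BeLi} for $(iii)$.

\begin{theorem}\label{known}
Let $1\le p,q<\infty$. Items $(i)$ and $(ii)$ hold both for coarse and for uniform embeddings.
\begin{enumerate}[(i)]
\item If $q\le\max\{p,2\}$, then $L_q$ embeds into $L_p$. Otherwise $\ell_q$ does not embed into $L_p$.
\item If $q\le\max\{p,2\}$, then $\ell_q$ embeds into $\ell_p$.
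\item If $q\le2$, there is $\psi:L_q\to\ell_2$ with $\|\psi(x)-\psi(y)\|=\|x-y\|^{q/2}$ for all $x,y$.
\end{enumerate}
\end{theorem}

We define asymptotic smoothness through the compact spatial games of \cite[Section 2]{CL}. A game on $Y$ lasts $n$ rounds. In round $i$, Player I picks a closed finite codimensional subspace $Y_i$ of $Y$, and Player II answers with a norm compact subset $C_i$ of the unit ball of $Y_i$.

\begin{definition}
Let $1<p<\infty$. The space $Y$ has $\mathsf A_p$ if there is $c>0$ such that, for every $n$, Player I has a strategy which ensures that
\[\Big\|\sum_{i=1}^n\lambda_iy_i\Big\|\le c\Big(\sum_{i=1}^n|\lambda_i|^p\Big)^{1/p}\]
for all $y_i\in C_i$ and all scalars $\lambda_i$. It has $\mathsf N_p$ if this is only required for $\lambda_1=\cdots=\lambda_n=1$.
\end{definition}

We have $\mathsf A_p\subset\mathsf N_p\subset\mathsf A_{p_0}$ whenever $1<p_0<p$, and every $p$-asymptotically uniformly smooth space has $\mathsf A_p$ (see \cite{Causey,CFL}). In particular $\ell_p$ and $\ell_r(\ell_p)$ have $\mathsf A_p$ for $1<p\le r<\infty$, and $L_r$ has $\mathsf A_2$ for $2\le r<\infty$.

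The space $Y$ has \emph{cotype} $r$ with constant $C_0$ if $\sum_j\|y_j\|^r\le C_0^r\,\E\|\sum_j\delta_jy_j\|^r$ for all finite families in $Y$, where the $\delta_j$ are independent uniform signs. By Fubini's theorem, $L_r(\mu;Y)$ then satisfies the same inequality.

\begin{definition}[\cite{Pisier10}]
For $\eps>0$, consider the operators $V:L_2(\mu)\to L_2(\mu')$ of norm at most $\eps$ which are contractions for the $L_1$ norms and for the $L_\infty$ norms. Let $\Delta_Y(\eps)$ be the supremum of the norms of $V\otimes \mathrm{Id}_Y:L_2(\mu;Y)\to L_2(\mu';Y)$ over all such $V$. The space $Y$ is \emph{uniformly curved} if $\Delta_Y(\eps)\to0$ as $\eps\to0$.
\end{definition}

This property passes to subspaces and quotients. By interpolation it holds for $L_p$, $\ell_p$, $\ell_r(\ell_p)$ and the Schatten class $S_p$ when $1<p,r<\infty$, and for all super-reflexive Banach lattices \cite{Pisier79}. Uniformly curved spaces are super-reflexive \cite{Pisier10}, so the following theorem of James applies to them.

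\begin{theorem}[\cite{James}]\label{james}
Let $Y$ be super-reflexive and $\Lambda\ge1$. There are $\gamma,C_2\in[1,\infty)$ such that $(\sum_k\|y_k\|^\gamma)^{1/\gamma}\le C_2\|\sum_ky_k\|$ for every finite basic sequence $(y_k)$ in $Y$ with basis constant at most $\Lambda$.
\end{theorem}

\section{First tools}\label{tools}

\subsection{Decompositions produced by the game}

For finite dimensional subspaces $E_0,\ldots,E_M$ of $Y$, possibly zero, and an interval $I\subset[0,M]$, we put $E_I=\sum_{l\in I}E_l$. We say that $(E_l)_{l=0}^M$ is \emph{$(p,L,\Lambda)$-good} if the following two conditions hold.
\begin{enumerate}
\item[(G1)] The sum $E_{[0,M]}$ is direct, and the natural projection $P_I:E_{[0,M]}\to E_I$ has norm at most $\Lambda$ for every interval $I$.
\item[(G2)] If $I_1<\cdots<I_L$ are intervals of $[M]$ and $y_i\in E_{I_i}$, then $\|\sum_{i}y_i\|\le\Lambda(\sum_i\|y_i\|^p)^{1/p}$.
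\end{enumerate}

\begin{lemma}\label{game}
Let $Y$ have $\mathsf A_p$. There is $\Lambda\ge1$ with the following property for all $L\le M$. One can assign to each finite sequence $E_0,\ldots,E_{l-1}$ of finite dimensional subspaces a closed finite codimensional subspace $Y_l$, so that $(E_l)_{l=0}^M$ is $(p,L,\Lambda)$-good whenever $E_l\subset Y_l$ for all $l\in[M]$.
\end{lemma}

\begin{proof}
We intersect strategies as in \cite[Subsection 4.1]{CL}. Let $c$ be given by $\mathsf A_p$, and let $\chi$ be a winning strategy for the game with $L$ rounds. Choose $Y_l$ to meet three requirements. First, $Y_l\subset Y_{l-1}$, where $Y_0=Y$. Second, $\|e\|\le2\|e+y\|$ for all $e\in E_{[0,l-1]}$ and $y\in Y_l$. Third, $Y_l\subset\chi(B_{E_{I_1}},\ldots,B_{E_{I_k}})$ for all $0\le k<L$ and all intervals $I_1<\cdots<I_k$ of $[l-1]$, where $B_E$ denotes the unit ball of $E$.

The first two requirements give (G1) with constant $4$. By the third, $(B_{E_{I_i}})_{i=1}^L$ is a play consistent with $\chi$ whenever $I_1<\cdots<I_L$. This gives (G2) with constant $c$.
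\end{proof}

\subsection{Smoothing on a product of cubes}\label{cubes}

Let $\Omega_0$, $J$ and $\Gamma$ be finite sets, and equip $\Omega=\Omega_0\times\{-1,1\}^{J\times\Gamma}$ with the uniform probability. The signs indexed by $\{j\}\times\Gamma$ form the \emph{row} $j$. For $H:\Omega\to Y$, we write $\|H\|_r$ for its norm in $L_r(\Omega;Y)$.

Let $\omega^j$ be obtained from $\omega\in\Omega$ by reversing \emph{all} the signs of row $j$, and set
\[D_jH(\omega)=\tfrac12\big(H(\omega)-H(\omega^j)\big).\]
Given numbers $t_j\in(0,\frac12]$, let $\omega'$ be obtained from $\omega$ by reversing each sign independently, with probability $t_j$ for a sign of row $j$. The associated \emph{noise operator} is $TH(\omega)=\E H(\omega')$. The operators $D_j$, $\mathrm{Id}-D_j$ and $T$ commute, and they are contractions for all the norms $\|\cdot\|_r$, $1\le r\le\infty$.

A bounded function, once smoothed, can only be sensitive to few rows.

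\begin{lemma}\label{few}
Let $2\le r<\infty$. Let $J'\subset J$ have $n$ elements, and assume that $t_j=t$ for $j\in J'$. Then for every $H:\Omega\to Y$,
\[\frac1n\sum_{j\in J'}\|D_jTH\|_r^r\le\Delta_Y\big((nt)^{-1/2}\big)^2\,\|H\|_\infty^r.\]
\end{lemma}

\begin{proof}
Give $\Omega\times J'$ the uniform probability. For scalar $h$, define $Vh(\omega,j)=D_jTh(\omega)$. This operator is a contraction for the $L_1$ and $L_\infty$ norms.

Consider a Walsh function, multiplied by any function on $\Omega_0$. It is fixed by $D_j$ if it involves an odd number of signs of row $j$, and it is annihilated by $D_j$ otherwise. Suppose that the first case occurs for exactly $k$ rows of $J'$. Then $T$ multiplies the function by a number in $[0,(1-2t)^k]$. Since $k(1-2t)^{2k}\le ke^{-4tk}\le 1/t$, Parseval's identity gives $\|V\|_{L_2\to L_2}\le(nt)^{-1/2}$. Therefore
\[\frac1n\sum_{j\in J'}\|D_jTH\|_2^2\le\Delta_Y\big((nt)^{-1/2}\big)^2\,\|H\|_2^2.\]
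We conclude with the inequality $\|D_jTH\|_r^r\le\|H\|_\infty^{r-2}\|D_jTH\|_2^2$.
\end{proof}

When the second differences are small, cotype applies to the first differences.

\begin{lemma}\label{cotype}
Let $Y$ have cotype $r$ with constant $C_0$, and let $S\subset J$ have $m$ elements. If $H:\Omega\to Y$ satisfies $\|D_jD_{j'}H\|_r\le\eta$ for all distinct $j,j'\in S$, then
\[\Big(\sum_{j\in S}\|D_jH\|_r^r\Big)^{1/r}\le C_0\big(2\|H\|_r+(m+1)2^m\eta\big).\]
\end{lemma}

\begin{proof}
For $A\subset S$, put $H_A=\prod_{j\in A}D_j\prod_{j\in S\setminus A}(\mathrm{Id}-D_j)H$. Then $D_jH=\sum_{A\ni j}H_A$ and $\|H_\varnothing\|_r\le\|H\|_r$. Also $\|H_A\|_r\le\eta$ if $|A|\ge2$.

Fix $\delta\in\{-1,1\}^S$. Reversing the rows $j$ for which $\delta_j=-1$ turns $H$ into the function $H^\delta=\sum_A(\prod_{j\in A}\delta_j)H_A$, which has the same norm as $H$. We have
\[\sum_{j\in S}\delta_jD_jH=H^\delta-H_\varnothing+\sum_{|A|\ge2}\Big(\sum_{j\in A}\delta_j-\prod_{j\in A}\delta_j\Big)H_A.\]
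The right-hand side has norm at most $2\|H\|_r+(m+1)2^m\eta$. It remains to apply the cotype inequality in $L_r(\Omega;Y)$.
\end{proof}

\subsection{A Ramsey argument}

\begin{lemma}\label{ramsey}
For all $L,K\in\N$ there is $M\in\N$ with the following property. Let $\eta>0$, and let real numbers $w(a,I)$ be given for all $a\in[M]^L$ and all intervals $I\subset[M]$. Assume that
\begin{equation}\label{gaps}
\min_{1\le k\le K}w\big(a,(u_{k-1},u_k]\big)\le\eta
\end{equation}
for all $a\in[M]^L$ and all $u_0<\cdots<u_K$ in $[M]$. Then there is $\mathbb M\subset[M]$ with at least $2L+2$ elements such that $w(a,(u,u'])\le\eta$ whenever $a\subset\mathbb M$, $u<u'$ belong to $\mathbb M$, and $a\cap[u,u']=\varnothing$.
\end{lemma}

\begin{proof}
Colour each subset $b=\{b_1<\cdots<b_{L+2}\}$ of $[M]$ by the set of those $i\in[L+1]$ for which $w(b\setminus\{b_i,b_{i+1}\},(b_i,b_{i+1}])\le\eta$. There are $2^{L+1}$ colours. If $M$ is large enough, Ramsey's theorem provides a homogeneous set $\mathbb M$ with $2L+K+2$ elements.

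Fix $i\in[L+1]$. Inside $\mathbb M$, choose $u_0<\cdots<u_K$ and a set $a\in[M]^L$ with $i-1$ elements below $u_0$ and all its other elements above $u_K$. By \eqref{gaps}, $i$ belongs to the colour of $a\cup\{u_{k-1},u_k\}$ for some $k$. So the common colour is the whole of $[L+1]$, which is the required conclusion.
\end{proof}

\section{Reducing to a finite configuration}\label{reduction}

Fix integers $L\le M$ and $N$, a set $J=[n]$, and for each $j\in J$ a \emph{pattern} $a_j\in[M]^L$. We call the elements of $[M]$ \emph{stages}. For $0\le u\le M$, let
\[\nu(u)=|\{j\in J:\max a_j>u\}|.\]
Let $\mathfrak S_n$ be the group of permutations of $J$. We use the notation of Subsection \ref{cubes} for
\[\Omega=\mathfrak S_n\times\{-1,1\}^{J\times[M]\times[N]}.\]
For $\tau\in\mathfrak S_n$, put $U_\tau H(\pi,\eps)=H(\pi\tau,\eps^\tau)$, where $\eps^\tau_{j,l,i}=\eps_{\tau(j),l,i}$. This operator is an isometry for each norm $\|\cdot\|_r$, and
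\begin{equation}\label{commute}
D_jU_\tau=U_\tau D_{\tau^{-1}(j)}.
\end{equation}

\begin{proposition}\label{model}
Let $Y$ be a reflexive space with $\mathsf A_p$, and let $\Lambda$ be given by Lemma \ref{game}. Let $f:\ell_q(\ell_s)\to Y$ satisfy \eqref{f}. Then there are a map $x:\Omega\to\ell_q(\ell_s)$, a $(p,L,\Lambda)$-good sequence $(E_l)_{l=0}^M$ in $Y$, and maps $Z_l:\Omega\to E_l$ with the following properties, where $Z_I=\sum_{l\in I}Z_l$.
\begin{enumerate}[(i)]
\item Suppose that, for each $j$, the signs $\eps$ and $\eps'$ differ at exactly $d_j$ of the indices $(j,l,i)$ with $l\in a_j$. Then
\[\|x(\pi,\eps)-x(\pi,\eps')\|^q=R^q\sum_{j\in J}\Big(\frac{d_j}{LN}\Big)^{q/s}.\]
\item For $\tau\in\mathfrak S_n$ and $\omega\in\Omega$,
\[\|x(\omega)-U_\tau x(\omega)\|^q=R^q\sum_{j\in J}\Big(\frac{|a_j\triangle a_{\tau(j)}|}{2L}\Big)^{q/s}.\]
\item $\|f\circ x-Z_{[0,M]}\|_\infty\le1$.
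\item $U_\tau Z_l=Z_l$ for all $l$, whenever $a_{\tau(j)}=a_j$ for all $j$.
\item $D_jZ_l=0$ whenever $l<\min a_j$.
\item $\|Z_{(u,M]}\|_\infty\le2+2R\nu(u)$ for $0\le u\le M$.
\end{enumerate}
\end{proposition}

It is essential that the bound in $(vi)$ depends neither on $N$ nor on the number of rows whose pattern ends by stage $u$.

\begin{proof}
Order $\Sigma=[M]\times J\times[N]$ lexicographically, and say that $(l,v,i)\in\Sigma$ has stage $l$. Let $\mathcal B$ be the finite set of all rearrangements $b=(b_v)_{v\in J}$ of $(a_j)_{j\in J}$. For $b\in\mathcal B$ and $k\in\N^\Sigma$, put
\[x_b(k)=\frac{R}{(2LN)^{1/s}}\sum_{v\in J}\ \sum_{l\in b_v}\ \sum_{i=1}^Ne_{v,k(l,v,i)}.\]
Each map $f\circ x_b$ is bounded. Fix a free ultrafilter $\mathcal U$ on $\N$. Since $Y$ is reflexive, we can take weak limits of $f(x_b(k))$ along $\mathcal U$ in one variable after another, beginning with the last. For $0\le l\le M$, let $\varphi_{b,l}(k)$ be the result of eliminating in this way all the variables of stage greater than $l$. Thus $\varphi_{b,M}=f\circ x_b$ and $\varphi_{b,0}$ is constant. The map $\varphi_{b,l}$ depends only on the variables $k(l',v,i)$ with $l'\le l$ and $l'\in b_v$.

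We now choose integers $k^{-1}(\sigma)<k^{1}(\sigma)$ for each $\sigma\in\Sigma$ in turn, both larger than all those chosen before. For $\delta\in\{-1,1\}^\Sigma$, we write $k^\delta$ for the increasing family $\sigma\mapsto k^{\delta(\sigma)}(\sigma)$. The spaces $E_l$ are built at the same time.

Let $y_0(b,\delta)=\varphi_{b,0}$, and let $E_0$ be the span of these vectors. Suppose that $E_0,\ldots,E_{l-1}$ and the integers of the stages before $l$ have been chosen. Let $Y_l$ be given by Lemma \ref{game}. The difference $\varphi_{b,l}-\varphi_{b,l-1}$ is a telescopic sum with one term for each $\sigma$ of stage $l$. The term of index $\sigma$ depends only on the variables up to $\sigma$, and it tends weakly to $0$ as $k(\sigma)$ runs along $\mathcal U$. As $Y/Y_l$ is finite dimensional, its distance to $Y_l$ tends to $0$. There are only finitely many values of $b$ and of the earlier signs. So we can choose $k^{-1}(\sigma)$ and $k^1(\sigma)$ to make this distance less than $1/|\Sigma|$ in every case.

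Once stage $l$ is completed, each of the finitely many vectors $\varphi_{b,l}(k^\delta)-\varphi_{b,l-1}(k^\delta)$ lies within $1/M$ of some $y_l(b,\delta)\in Y_l$. We use the same approximant for equal vectors. Let $E_l$ be the span of the $y_l(b,\delta)$. This ends the recursion, and $(E_l)_{l=0}^M$ is good by Lemma \ref{game}.

To $(\pi,\eps)\in\Omega$ we associate $b$ and $\delta$ by the formulas $b_{\pi(j)}=a_j$ and $\delta(l,\pi(j),i)=\eps_{j,l,i}$. We set
\[x(\pi,\eps)=x_b(k^\delta),\qquad Z_l(\pi,\eps)=y_l(b,\delta).\]
The chosen integers are all distinct, which gives $(i)$. Replacing $(\pi,\eps)$ by $(\pi\tau,\eps^\tau)$ leaves $\delta$ unchanged, and changes $b_{\pi(\tau(j))}$ from $a_{\tau(j)}$ to $a_j$. This gives $(ii)$ and $(iv)$. Item $(iii)$ follows by telescoping. If $l<\min a_j$, then none of the maps $\varphi_{b,l'}$ with $l'\le l$ depends on a variable of the form $k(\cdot,\pi(j),\cdot)$, whence $(v)$.

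Finally, $Z_{(u,M]}(\pi,\eps)$ lies within $1$ of $f(x_b(k^\delta))-\varphi_{b,u}(k^\delta)$. This vector is an iterated weak limit of vectors $f(x_b(k^\delta))-f(x_b(k))$, where $k$ is increasing and agrees with $k^\delta$ on the stages up to $u$. The matrices $x_b(k^\delta)$ and $x_b(k)$ differ in at most $\nu(u)$ rows, and all their rows have norm at most $R$. So $(vi)$ follows from \eqref{f} and the weak lower semicontinuity of the norm.
\end{proof}

\section{The ratio of cotype to asymptotic smoothness}\label{ratio}

\begin{proof}[Proof of Theorem \ref{B}]
Let $f:\ell_q(\ell_s)\to Y$ and $R$ satisfy \eqref{f}. Then $Y$ contains a bounded infinite separated set, so it is infinite dimensional. Playing sets of the form $\{y_i,-y_i\}$ in the game defining $\mathsf N_p$, we get for every $n$ unit vectors $y_1,\ldots,y_n$ with $\|\sum_i\pm y_i\|\le cn^{1/p}$ for all signs. Hence $p\le r$.

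Assume, for a contradiction, that $q/s>r/p$. In particular $q>s$. After decreasing $p$ slightly, we may assume that $Y$ has $\mathsf A_p$.

\smallskip
$(1)$ \emph{Choice of the parameters.} Let $C_0$ be the cotype constant of $Y$, and let $\Lambda$ be given by Lemma \ref{game}. Let $\gamma$ and $C_2$ be given by Theorem \ref{james}. We may take $\gamma\ge r$. Put
\[B=\Lambda(R+2),\qquad C_1=C_0\big(2\Lambda(4R+7)+1\big).\]
Since $\frac1p<\frac q{sr}$, we can fix $L$ such that
\begin{equation}\label{L}
\Lambda(C_1+1)L^{\frac1p-\frac q{sr}}<1.
\end{equation}
Let
\[m=\lceil L^{q/s}\rceil,\qquad \eta=\frac1{(m+1)2^{m+1}},\qquad K=\lceil(C_2B/\eta)^\gamma\rceil,\]
and let $M$ be given by Lemma \ref{ramsey} for $L$ and $K$.

Fix $\beta$ with $s/q<\beta<1$. Each pattern $a\in[M]^L$ will be carried by a set $J_a$ of $n_a$ rows, and $J$ will be the disjoint union of these sets. For $j\in J_a$ we take $t_j=n_a^{-\beta}$. Put
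\[\theta_a=\Delta_Y\big(n_a^{(\beta-1)/2}\big)^{2/r}.\]
Note that $\theta_a\to0$ as $n_a\to\infty$, and that $\nu(\max a)$ involves only the numbers $n_{a'}$ with $\max a'>\max a$. So, by decreasing induction on $\max a$, we can choose $n_a\ge2m$ so large that $n_a^{-\beta}\le\frac12$,
\begin{equation}\label{theta}
2\theta_aB\le\eta,\qquad\theta_a\big(2+2R\nu(\max a)\big)\le\eta,
\end{equation}
and $R^qn_a^{1-\beta q/s}<\binom ML^{-1}$. The last condition gives $R^q\sum_{j\in J}t_j^{q/s}<1$. By the law of large numbers we can then fix $N$ such that
\begin{equation}\label{N}
R^q\sum_{j\in J}\E\Big(\frac{d_j}{LN}\Big)^{q/s}\le1,
\end{equation}
where $d_j$ is a binomial variable with parameters $LN$ and $t_j$.

\smallskip
$(2)$ \emph{The smoothed map.} We apply Proposition \ref{model}, and we refer to its items by their numbers. Let $T$ be the noise operator associated with $(t_j)$. For an interval $I\subset[0,M]$, put
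\[F=f\circ x,\qquad G_I=TZ_I,\qquad G=G_{[0,M]}.\]
The map $G_I$ takes its values in $E_I$, and $G_I=P_I\circ G$.

By $(i)$, \eqref{N} and \eqref{f}, we have $\|TF-F\|_\infty\le2$. With $(iii)$, this gives
\begin{equation}\label{GF}
\|G-F\|_\infty\le3.
\end{equation}
By $(i)$ again, $\|x(\omega)-x(\omega^j)\|=R$. Hence $5\le\|D_jF(\omega)\|\le\frac12(R+1)$ for all $\omega$. Using \eqref{GF} for the first inequality below, and $(iii)$ and (G1) for the second, we get
\begin{equation}\label{bounds}
\|D_jG\|_r\ge2,\qquad\|D_jG_I\|_\infty\le\|D_jZ_I\|_\infty\le B.
\end{equation}

If $\tau$ preserves every $J_a$, then $U_\tau$ commutes with $T$, and so $U_\tau G_I=G_I$ by $(iv)$. It follows from \eqref{commute} that
\[w(a,I)=\|D_jG_I\|_r\]
does not depend on the choice of $j\in J_a$. For the same reason, $\|D_jD_{j'}G_I\|_r$ takes the same value for all distinct $j,j'\in J_a$.

\begin{claim}\label{ends}
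We have $w(a,[0,u])=0$ if $u<\min a$, and $w(a,(u,M])\le\eta$ if $u\ge\max a$.
\end{claim}

The first assertion follows from $(v)$. For the second, Lemma \ref{few} applied to $J_a$ gives $w(a,(u,M])\le\theta_a\|Z_{(u,M]}\|_\infty$. Since $\nu(u)\le\nu(\max a)$, this is at most $\eta$ by $(vi)$ and \eqref{theta}.

\begin{claim}\label{move}
If $|a\triangle a'|=2$, then $|w(a,I)-w(a',I)|\le C_1m^{-1/r}$ for every interval $I$.
\end{claim}

Fix $j\in J_a$, and apply Lemma \ref{few} to the set $J_a$ and the function $D_jZ_I$. The $n_a-1$ terms with $j'\ne j$ are equal. So, by \eqref{bounds} and \eqref{theta},
\begin{equation}\label{second}
\|D_jD_{j'}G_I\|_r\le2\theta_aB\le\eta\qquad\text{for all distinct }j,j'\in J_a.
\end{equation}
The same holds for $a'$. Choose $S\subset J_a$ and $S'\subset J_{a'}$ with $m$ elements each. Let $\tau$ be an involution of $J$ which exchanges $S$ and $S'$ and fixes all other rows. By $(ii)$,
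\[\|x-U_\tau x\|_\infty=R(2m)^{1/q}L^{-1/s}\le4R.\]
Put $H=G_I-U_\tau G_I=P_I\circ(G-U_\tau G)$. Then \eqref{f}, \eqref{GF} and (G1) give $\|H\|_\infty\le\Lambda(4R+7)$. By \eqref{commute} and \eqref{second}, $\|D_jD_{j'}H\|_r\le2\eta$ for all distinct $j,j'\in S$. Lemma \ref{cotype} and the choice of $\eta$ now yield
\[\Big(\sum_{j\in S}\|D_jH\|_r^r\Big)^{1/r}\le C_1.\]
On the other hand, for $j\in S$ we have $D_jH=D_jG_I-U_\tau D_{\tau(j)}G_I$ and $\tau(j)\in J_{a'}$. Hence $\|D_jH\|_r\ge|w(a,I)-w(a',I)|$. This proves Claim \ref{move}.

\begin{claim}\label{lower}
The numbers $w(a,I)$ satisfy \eqref{gaps}.
\end{claim}

Let $j\in J_a$, $u_0<\cdots<u_K$ and $\omega\in\Omega$. Put $y_k=D_jG_{(u_{k-1},u_k]}(\omega)$. By (G1), the non-zero vectors among the $y_k$ form a basic sequence with constant at most $\Lambda$. Their sum has norm at most $B$ by \eqref{bounds}. So $\sum_k\|y_k\|^\gamma\le(C_2B)^\gamma$. Integrating over $\Omega$ and using $\gamma\ge r$, we obtain
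\[\sum_{k=1}^Kw\big(a,(u_{k-1},u_k]\big)^\gamma\le(C_2B)^\gamma\le K\eta^\gamma.\]
This proves Claim \ref{lower}.

\smallskip
$(3)$ \emph{Conclusion.} Let $\mathbb M$ be given by Lemma \ref{ramsey}, and choose in $\mathbb M$ elements
\[u_0<l_1<u_1<l_2<\cdots<l_L<u_L<l_*.\]
Let $a=\{l_1,\ldots,l_L\}$ and $I_i=(u_{i-1},u_i]$. For each $i\in[L]$, the pattern $a'=(a\setminus\{l_i\})\cup\{l_*\}$ does not meet $[u_{i-1},u_i]$, so $w(a',I_i)\le\eta$. By Claim \ref{move},
\[w(a,I_i)\le\eta+C_1m^{-1/r}\le(C_1+1)L^{-q/(sr)}.\]
We apply (G2) at each point of $\Omega$, and then the triangle inequality in $L_{r/p}(\Omega)$. Together with \eqref{L}, this gives
\[w\big(a,(u_0,u_L]\big)\le\Lambda\Big(\sum_{i=1}^Lw(a,I_i)^p\Big)^{1/p}<1.\]
Finally, by \eqref{bounds} and Claim \ref{ends},
\[2\le w(a,[0,M])\le w(a,[0,u_0])+w\big(a,(u_0,u_L]\big)+w\big(a,(u_L,M]\big)<1+\eta.\]
Since $\eta<1$, this is a contradiction.
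\end{proof}

\section{Reducing to additive maps}\label{additive}

For Theorem \ref{C} we need two local facts about maps into $L_p$. Both rest on a continuous version of \eqref{second}. Let $E=\R^d$, with Euclidean norm $|\cdot|$. We denote by $c_{00}(E)$ the space of finitely supported sequences in $E$. We write $ve_j$ for the sequence whose $j$-th term is $v$ and whose other terms vanish.

\begin{lemma}\label{sum}
Let $2\le p<\infty$. Equip $c_{00}(E)$ with a norm which is invariant under permutations of the terms, and which satisfies $\|x\|\le C(\sum_j|x_j|^u)^{1/u}$ for some $C>0$ and $u>2$. Let $f:c_{00}(E)\to L_p$ satisfy \eqref{f}. Then there are a space $W=L_p(\mu)$ and maps $\phi_j:E\to W$ with $\phi_j(0)=0$ such that, with $\Phi(x)=\sum_j\phi_j(x_j)$,
\begin{enumerate}[(i)]
\item $\|\Phi(x)-\Phi(y)\|\le2+\|x-y\|$ for all $x,y$;
\item $\|\Phi(x)-\Phi(y)\|\ge1$ whenever $\|x-y\|\ge R$;
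\item for $v,v'\in E$, the number $\|\phi_j(v)-\phi_j(v')\|$ does not depend on $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $n$. Let $\kappa:E^n\to E^n$ be a Borel map with countable range and $\|\kappa(z)-z\|\le\frac12$, and put $f_n=f\circ\kappa$. Choose $c>0$, independent of $n$, so that for $\sigma_n=cn^{-1/u}$ the cube $[-\sigma_n,\sigma_n]^{dn}$ lies in the ball of radius $\frac12$. Let $\mu_n$ be the uniform probability on this cube, and let $g_n=f_n*\mu_n$. Then
\begin{equation}\label{gn}
\|g_n(z)-g_n(z')\|\le2+\|z-z'\|,\qquad\|g_n(z)-f(z)\|\le2.
\end{equation}

For $v\in E$, define an operator from functions on $E^n$ to functions on $E^n\times[n]$ by
\[V_{n,v}h(z,j)=(h*\mu_n)(z+ve_j)-(h*\mu_n)(z).\]
Here $E^n$ carries Lebesgue measure and $[n]$ the uniform probability. The norm of $V_{n,v}$ on $L_\infty$ is at most $2$. The inequality $(\sin t/t)^2\le(1+t^2/3)^{-1}$ gives $|\widehat{\mu_n}(\xi)|^2\le(1+\sigma_n^2|\xi|^2/3)^{-1}$. By Plancherel's theorem, the norm of $V_{n,v}$ on $L_2$ is thus at most $\sqrt3\,|v|/(\sigma_n\sqrt n)$. This tends to $0$ because $u>2$. By interpolation, the norm $\eps_n(v)$ of $V_{n,v}$ on $L_p$ tends to $0$ as well. By Fubini's theorem, the same bound holds for $L_p$-valued functions.

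Let $Q_n\subset E^n$ be a ball so large that its $(n+1)$-neighbourhood $Q_n'$ has at most twice its volume. Let $h:E^n\to L_p$ be bounded and Borel, and suppose that $\|ve_1\|\le n$. On $Q_n\times[n]$ we have $V_{n,v}h=V_{n,v}(h\mathbf 1_{Q'_n})$. So, with the normalized measure on $Q_n$,
\begin{equation}\label{V}
\|V_{n,v}h\|_{L_p(Q_n\times[n];L_p)}\le2\eps_n(v)\|h\|_\infty.
\end{equation}

For $x\in E^n$ and $\pi\in\mathfrak S_n$, let $\pi x=\sum_jx_je_{\pi(j)}$. Let $W_n=L_p(Q_n\times\mathfrak S_n;L_p)$, for the uniform probability, and define $\Phi_n(x)\in W_n$ by
\[\Phi_n(x)(z,\pi)=g_n(z+\pi x)-g_n(z).\]
Let $W$ be the ultraproduct of the $W_n$ along a free ultrafilter. It is an $L_p(\mu)$ space. The maps $\Phi_n$ induce a map $\Phi:c_{00}(E)\to W$, and we put $\phi_j(v)=\Phi(ve_j)$. Items $(i)$ and $(ii)$ follow from \eqref{gn}. Item $(iii)$ holds because $\pi(j)$ is uniformly distributed.

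It remains to check that $\Phi(x)=\sum_j\phi_j(x_j)$. Let $x$ be supported in $[j-1]$, let $v\in E$, and put $h_\pi=f_n(\cdot+\pi x)-f_n$. Then $\|h_\pi\|_\infty\le2+\|x\|$ and
\[\big(\Phi_n(x+ve_j)-\Phi_n(x)-\Phi_n(ve_j)\big)(z,\pi)=V_{n,v}h_\pi(z,\pi(j)).\]
Conditionally on $\pi(1),\ldots,\pi(j-1)$, the function $h_\pi$ is fixed and $\pi(j)$ is uniformly distributed on $n-j+1$ values. By \eqref{V}, the norm of the left-hand side in $W_n$ tends to $0$. So $\Phi(x+ve_j)=\Phi(x)+\phi_j(v)$, and we conclude by induction on $j$.
\end{proof}

\begin{proposition}\label{local}
Let $2<p<\infty$.
\begin{enumerate}[(i)]
\item If $\ell_p(X)$ embeds coarsely or uniformly into $L_p$, then $X$ is linearly isomorphic to a subspace of $L_p$.
\item If $1\le q<s<\infty$ and $s>2$, then $\ell_q(\ell_s)$ embeds neither coarsely nor uniformly into $L_p$.
\end{enumerate}
\end{proposition}

\begin{proof}
In both cases we start from a map satisfying \eqref{f}. We shall use that, in any $L_p(\mu)$ space,
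\begin{equation}\label{square}
\Big(\sum_j\|y_j\|^p\Big)^{1/p}\le\Big\|\Big(\sum_j|y_j|^2\Big)^{1/2}\Big\|\le\max_{\pm}\Big\|\sum_j\pm y_j\Big\|.
\end{equation}

$(i)$ By \eqref{f}, every $R$-separated subset of $X$ is countable, so $X$ is separable. Let $E$ be a finite dimensional subspace of $X$. We apply Lemma \ref{sum} to $c_{00}(E)\subset\ell_p(X)$. For $v,v'\in E$, each sum $\sum_{j\le m}\pm(\phi_j(v)-\phi_j(v'))$ has the form $\Phi(x)-\Phi(y)$ with $\|x-y\|=m^{1/p}\|v-v'\|$. By \eqref{square},
\[m^{1/p}\|\phi_1(v)-\phi_1(v')\|\le2+m^{1/p}\|v-v'\|.\]
Letting $m\to\infty$, we see that $\phi_1$ is $1$-Lipschitz. Since $W$ is reflexive, $\phi_1$ is differentiable almost everywhere.

Let $Q$ be the ball of $E$ with centre $0$ and radius $t>R$, with its normalized measure. Define a linear map $A:E\to L_p(Q;W)$ by $Av(z)=d\phi_1(z)v$. Then $\|A\|\le1$. If $\|v\|=R$, then for almost every $z$,
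\[1\le\|\phi_1(z+v)-\phi_1(z)\|\le\int_0^1\|d\phi_1(z+\lambda v)v\|\,d\lambda.\]
Integrating over the ball of radius $t-R$, we get $\|Av\|\ge(1-R/t)^{\dim E}$. For large $t$, this shows that $E$ is $2R$-isomorphic to a subspace of an $L_p(\mu)$ space. By an ultraproduct argument, the separable space $X$ is isomorphic to a subspace of $L_p$.

$(ii)$ Fix $k\in\N$ and let $E=\R^k$. The first $k$ rows of $\ell_q(\ell_s)$ induce on $c_{00}(E)$ the norm $(\sum_{i\le k}(\sum_j|x_j(i)|^s)^{q/s})^{1/q}$. Lemma \ref{sum} applies with $u=s$. Let $v_i$ be $Rk^{-1/q}$ times the $i$-th unit vector of $E$, and put $y_{i,j}=\phi_j(v_i)$. For every set $S$ of $m$ integers and all signs,
\[\Big\|\sum_{j\in S}\pm y_{i,j}\Big\|\le2+Rk^{-1/q}m^{1/s}.\]
We use \eqref{square} twice, first with $m=\lfloor k^{s/q}\rfloor$ and then with $m$ arbitrary. We get
\[\|y_{i,j}\|^p\le\frac{(2+R)^p}{\lfloor k^{s/q}\rfloor},\qquad\Big\|\frac1m\sum_{j\in S}|y_{i,j}|\Big\|\le\frac{2+Rm^{1/s}}{\sqrt m}.\]
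Take disjoint sets $S_1,\ldots,S_k$ of $m$ integers each, and choose $j_i\in S_i$ uniformly and independently. The vector $\sum_iv_ie_{j_i}$ has norm $R$, so $\|\sum_iy_{i,j_i}\|\ge1$. Rosenthal's inequality \cite{Rosenthal} states that independent non-negative variables satisfy $\E(\sum_i\xi_i)^p\le c_p(\sum_i\E\xi_i^p+(\sum_i\E\xi_i)^p)$. Applying it pointwise to $\xi_i=|y_{i,j_i}|$ and integrating, we obtain
\[1\le c_p\Big(\frac{k(2+R)^p}{\lfloor k^{s/q}\rfloor}+\Big(\frac{k(2+Rm^{1/s})}{\sqrt m}\Big)^p\Big).\]
Let $m\to\infty$ and then $k\to\infty$. Since $s>2$ and $s>q$, we reach a contradiction.
\end{proof}

\section{Embeddings into $\ell_p$ and optimality}\label{final}

In this section, ``embeds'' may be read throughout as ``embeds coarsely'', or throughout as ``embeds uniformly''.

\begin{proposition}\label{never}
If $1\le s<q<\infty$, then $\ell_q(\ell_s)$ does not embed into $\ell_p$ for any $1\le p<\infty$.
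\end{proposition}

\begin{proof}
By Theorem \ref{known}$(ii)$, we may assume that $p\ge2$. Then $\ell_p$ is uniformly curved, and has cotype $p$ and property $\mathsf N_p$. If there were an embedding, Theorem \ref{B} would give $q/s\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
If $q\le2$, then $L_q$ embeds into $\ell_2$, and hence into $\ell_p$, by Theorem \ref{known}. If $q>2$, we apply Proposition \ref{never} to the space $\ell_q(\ell_2)$, which is isometric to a subspace of $L_q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
$(i)$ If $q\le s\le2$, then $\ell_s$, and hence $\ell_q(\ell_s)$, is isometric to a subspace of $L_q$. So it embeds into $\ell_p$ by Theorem \ref{A}. The case $q=s>2$ is decided by Theorem \ref{known}. The case $q>s$ is Proposition \ref{never}. If $q<s$ and $s>2$, we may assume that $p>2$ by Theorem \ref{known}$(ii)$, and we apply Proposition \ref{local}$(ii)$.

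$(ii)$ Both $\ell_q$ and $\ell_2$ embed into $\ell_p$, and therefore so does $\ell_q\oplus\ell_2$. For the converse we use a theorem of Haydon, Odell and Schlumprecht \cite{HOS}: for $2<q<\infty$, a subspace of $L_q$ is either isomorphic to a subspace of $\ell_q\oplus\ell_2$, or contains an isomorphic copy of $\ell_q(\ell_2)$. Proposition \ref{never} excludes the second alternative.

$(iii)$ The condition is clearly sufficient. Suppose that $\ell_p(X)$ embeds into $\ell_p$. By Proposition \ref{local}$(i)$, $X$ is isomorphic to a subspace of $L_p$. By Proposition \ref{never}, $X$ contains no isomorphic copy of $\ell_2$. Johnson and Odell \cite{JO} proved that, for $2<p<\infty$, a subspace of $L_p$ with no copy of $\ell_2$ is isomorphic to a subspace of $\ell_p$.
\end{proof}

We finish with the optimality of Theorem \ref{B}. Item $(i)$ below shows that, for fixed $q$ and $s$, equality occurs with arbitrarily large $p$. So no bound on $p$ alone is possible. Item $(ii)$ shows that Theorem \ref{B} can give the exact threshold for the target $L_r$. For instance, $\ell_2(\ell_1)$ embeds into $L_r$ if and only if $r\ge4$.

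\begin{proposition}
Let $1\le s<q<\infty$.
\begin{enumerate}[(i)]
\item For every $\lambda\ge2$, the space $\ell_q(\ell_s)$ embeds into $\ell_{\lambda q}(\ell_{\lambda s})$, which is uniformly curved and has cotype $\lambda q$ and property $\mathsf A_{\lambda s}$.
\item If $s\le2\le r<\infty$, then $\ell_q(\ell_s)$ embeds into $L_r$ if and only if $r\ge2q/s$.
\end{enumerate}
\end{proposition}

\begin{proof}
$(i)$ By Assouad's theorem \cite{Assouad}, there are $d\in\N$ and $\psi:\R\to\R^d$ such that $\psi(0)=0$ and $|\psi(t)-\psi(t')|$ is equivalent to $|t-t'|^{1/\lambda}$. Apply $\psi$ to every entry of a matrix, as is done for sequences in \cite{AB}. This gives a map $\Psi$ into $\ell_{\lambda q}(\ell_{\lambda s})$ such that $\|\Psi(x)-\Psi(y)\|$ is equivalent to $\|x-y\|^{1/\lambda}$.

$(ii)$ The space $L_r$ is uniformly curved, and has cotype $r$ and property $\mathsf N_2$. So the condition is necessary by Theorem \ref{B}. Conversely, Theorem \ref{known}$(iii)$ provides $\psi:\ell_s\to\ell_2$ with $\psi(0)=0$ and $\|\psi(x)-\psi(y)\|=\|x-y\|^{s/2}$. Applying $\psi$ to every row, we embed $\ell_q(\ell_s)$ into $\ell_{2q/s}(\ell_2)$. This is a subspace of $L_{2q/s}$, which embeds into $L_r$ for $r\ge2q/s$ by Theorem \ref{known}$(i)$.
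\end{proof}

\end{document}
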